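\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\n}{\mathbf n}
\newcommand{\rr}{\mathbf r}
\newcommand{\kk}{\mathbf k}
\newcommand{\e}{\mathbf e}
\newcommand{\mm}{\mathsf m}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Rational vertex algebras and $SL_2(\Z)$]{Rational Vertex Algebras Attached to Hyperbolic Elements of $SL_2(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a simple vertex operator algebra $\A(\n)$ to every conjugacy class of trace at least $3$ in $SL_2(\Z)$. It is an infinite extension of a product of Virasoro algebras with real quadratic irrational parameters, obtained by using Feigin--Frenkel duality to join regular representations in a cycle. We prove that $\A(\n)$ is $C_2$-cofinite and rational, classify its simple modules, and compute their characters and $S$-matrix. Cycles of length one give Flohr's parabolic $W$-algebras of central charge $1-24k$. Their rationality was predicted in 1992 and had been proved for finitely many $k$. Longer cycles give, among others, the Haagerup--Izumi modular data of every odd order, up to a pointed factor and Galois conjugation.
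\end{abstract}
\maketitle

\section{Introduction}

\subsection{Regular representations and Feigin--Frenkel duality}
Let $Vir_t$ be the Virasoro vertex algebra of central charge $13-6t-6/t$, and let $L^t_{r,s}$, $r,s\ge1$, be its simple module of conformal weight $\frac{(rt-s)^2-(t-1)^2}{4t}$. Applying Drinfeld--Sokolov reduction to both sides of the chiral differential operators on $SL_2$ gives a Virasoro version of the regular representation \cite{FS,Ar},
\begin{equation}\label{regular}
\bigoplus_{r\ge1}L^{\check t}_{r,1}\otimes L^{t}_{r,1},\qquad t+\check t=0.
\end{equation}
It has shifted variants with $t+\check t\in\Z$ \cite{CG,CMY}.

Feigin--Frenkel duality says that $Vir_t=Vir_{1/t}$ and $L^t_{r,s}=L^{1/t}_{s,r}$. Adamovi\'c and Milas \cite{AM} observed that a Virasoro factor of the regular representation can be read at the dual parameter, and then extended by a construction belonging to that parameter. Taking inverse Hamiltonian reduction for this construction, they obtained simple vertex algebras $\mathcal C_p$ with finite-dimensional weight spaces and modular characters.

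We use the same change of parameter, but we extend the dual factor by another copy of (\ref{regular}), and continue until the chain closes up. Chains of this kind occur in \cite{BFL,CG,FG}. Closing the chain forces $t$ to be a fixed point of an element of $SL_2(\Z)$. We show that for hyperbolic elements the result is rational.

\subsection{Parabolic $W$-algebras and Haagerup--Izumi data}
Starting from examples in \cite{B+}, Flohr \cite{Fl} introduced the \emph{parabolic} $W$-algebras
\[
\mathcal W(2,8k)=\bigoplus_{r\ \mathrm{odd}}L^t_{r,r}\quad(4k\in\Z_{>0}),\qquad
\mathcal W(2,3k)=\bigoplus_{r\ge1}L^t_{r,r}\quad(2k\in\Z_{>0}),
\]
where $t+1/t=n:=4k+2$, so that $c=1-24k$. He read off a list of modules from the modular transforms of the vacuum character, and concluded that these models are rational, with effective central charge $1$. This physical argument does not establish $C_2$-cofiniteness or complete reducibility.

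The problem returned in connection with exotic modular data. Gang, Kim and Lee \cite{GK,GKL} predicted rational conformal field theories with non-unitary versions of the Haagerup--Izumi data of Evans and Gannon \cite{EG}, and Jeong and Sohn \cite{JS} proposed further families. Evans \cite{Ev} related the prediction of \cite{GKL} to Flohr's models and proved strong rationality for $5\le n\le11$ by explicit computations. To our knowledge, rationality was known only for finitely many $n$.

There has also been much progress on the unitary and categorical sides. The Haagerup center has been realized by vertex operator algebras of central charge $8$ (see \cite{DJX} for the constructions of Huang, Jiao and Riesen), and \cite{ER} treats untwisted Haagerup--Izumi centers. Infinite families of Haagerup--Izumi and near-group fusion categories are constructed in \cite{HuT,GSY,RW}. We do not use these results.

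\subsection{Main results}
A \emph{cycle} is a sequence $\n=(n_j)_{j\in\Z/m}$, $m\ge1$, of integers $n_j\ge2$, not all equal to $2$. Put
\[
\gamma=\begin{pmatrix}n_m&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}n_1&-1\\1&0\end{pmatrix},\qquad N=\operatorname{tr}\gamma .
\]
By the reduction theory behind the resolution of cusps \cite{Hi}, every conjugacy class of trace $N\ge3$ in $SL_2(\Z)$ arises in this way. There are unique real numbers $t_j\ge1$, all quadratic irrationals, with
\begin{equation}\label{tj}
t_j+\frac1{t_{j-1}}=n_j\qquad(j\in\Z/m).
\end{equation}

\begin{theorem}\label{main1}
For every cycle $\n$, the module
\[
\A(\n)=\bigoplus_{r_1,\dots,r_m\ \mathrm{odd}}L^{t_1}_{r_1,r_2}\otimes L^{t_2}_{r_2,r_3}\otimes\cdots\otimes L^{t_m}_{r_m,r_1}
\]
has a structure of simple vertex operator algebra extending $\bigotimes_jVir_{t_j}$, unique up to isomorphism. It is strongly rational, of central charge $\sum_j(13-6n_j)$, and has exactly $2^m(N+1)$ simple modules.
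\end{theorem}

The modules are governed by two lattices. Let $Q_\pm$ be the group of integer sequences $(a_j)_{j\in\Z}$ with $a_{j+m}=\pm a_j$, and set
\[
(Ba)_j=n_ja_j-a_{j-1}-a_{j+1},\qquad (a,a')=\sum_{j=1}^m(Ba)_ja'_j,\qquad \lambda_j(a)=t_ja_j-a_{j+1}.
\]
Then $Q_\pm$ is positive definite of determinant $N\mp2$. Let $P_\pm$ be its dual lattice and $D_\pm=P_\pm/2Q_\pm$. Both $D_+$ and $D_-$ contain $H=Q_\pm/2Q_\pm=(\Z/2)^m$. Put $\rho=(1,\dots,1)\in Q_+$, $d_\pm=|D_\pm|^{-1/2}$, $\langle x,x'\rangle=\cos\pi(x,x')$, and
\[
\Theta^\pm_x=\sum_{a\in x}\ \prod_{j=1}^m\frac{q_j^{\lambda_j(a)^2/4t_j}}{\eta(\tau_j)}\qquad(x\in D_\pm,\ q_j=e^{2\pi i\tau_j}).
\]

\begin{theorem}\label{main2}
The simple $\A(\n)$-modules are $A_y$ and $X_y$ for $y\in H$, and $M_x=M_{-x}$ for $x\in D_\pm\setminus H$. Here $A_\rho=\A(\n)$, the $A_y$ are simple currents, and
\[
\ch[A_y]=\tfrac12(\Theta^+_y-\Theta^-_y),\qquad \ch[X_y]=\tfrac12(\Theta^+_y+\Theta^-_y),\qquad \ch[M_x]=\Theta^\pm_x .
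\]
For $y,y'\in H$ and $x,x'\in D_\pm\setminus H$, the entries of the $S$-matrix are
\begin{gather*}
S_{A_y,A_{y'}}=S_{X_y,X_{y'}}=\tfrac12(d_++d_-)\langle y,y'\rangle,\qquad S_{A_y,X_{y'}}=\tfrac12(d_+-d_-)\langle y,y'\rangle,\\
S_{A_y,M_x}=\pm d_\pm\langle y,x\rangle,\qquad S_{X_y,M_x}=d_\pm\langle y,x\rangle,\qquad S_{M_x,M_{x'}}=2d_\pm\langle x,x'\rangle .
\end{gather*}
For $x\in D_+\setminus H$ and $x'\in D_-\setminus H$ we have $S_{M_x,M_{x'}}=0$.
\end{theorem}

We single out three consequences.
\begin{itemize}
\item For $m=1$ we have $\A(n)=\mathcal W(2,8k)$. So all parabolic $W$-algebras are rational (Corollary \ref{flohr}).
\item For odd $N$, the module category is the product of a pointed category and a modular category of rank $N+1$. The data of the latter are built from two metric groups of orders $N-2$ and $N+2$ (Corollary \ref{odd}). Potential modular data of this type were studied in \cite{EG,GI}.
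\item For the cycle $(\nu+2,2,\dots,2)$ of odd length $\nu$, these data are Galois conjugate to the Haagerup--Izumi data of order $\nu$ (Corollary \ref{HI}).
\end{itemize}

Finiteness and semisimplicity have the same cause. Locality of a degenerate field matches a parameter of the $j$-th Virasoro factor with a rescaled parameter of the previous factor. A trip around the cycle rescales it by a nonzero power of an eigenvalue of $\gamma$, so it vanishes. In Section \ref{sec-c2} the parameter is a coordinate on the associated variety, viewed as an irregular vector in the sense of \cite{Ga}. In Section \ref{sec-four} it is the nilpotent part of $L_0$. The use of degenerate four-point functions to fix structure constants goes back to \cite{BPZ,Te}.

\subsection{Notation}
\begin{itemize}
\item $\e(x)=e^{2\pi ix}$.
\item \emph{Strongly rational} means simple, self-contragredient, of CFT type, $C_2$-cofinite and rational.
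\item Modules are grading-restricted generalized modules, and $M'$ is the contragredient of $M$.
\item $L^t(\lambda)$ is the simple $Vir_t$-module of weight $h_t(\lambda)=\frac{\lambda^2-(t-1)^2}{4t}$. The \emph{momentum} $\lambda$ is defined up to sign. Thus $L^t_{r,s}=L^t(rt-s)$ and $L^t(\lambda)=L^{1/t}(\lambda/t)$.
\item $U=\bigotimes_jVir_{t_j}$, with conformal vectors $\omega_j$, modes $L^{(j)}_n$ and central charges $c_j$. We put $\ch[M]=\operatorname{tr}_M\prod_jq_j^{L_0^{(j)}-c_j/24}$.
\item For $\rr\in Q_+$ with positive entries, $L_\rr=\bigotimes_jL^{t_j}_{r_j,r_{j+1}}$, with highest weight vector $v_\rr$. We call $\rr$ \emph{odd} if all $r_j$ are odd and positive.
\item $e_i\in Q_\pm$ has entry $1$ at $i$ and entry $0$ at all $j\not\equiv i\pmod m$.
\end{itemize}

\section{Virasoro modules at irrational parameter}

Let $t$ be irrational. The first two facts below are due to Feigin and Fuchs \cite{FF}, and the third is proved in \cite{CJORY}.
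\begin{itemize}
\item[(V1)] The Verma module of momentum $\lambda$ is simple unless $\pm\lambda=rt-s$ with $r,s\ge1$. In that case its composition factors are $L^t(rt-s)$ and $L^t(rt+s)$. These pairs are the only blocks with more than one simple module.
\item[(V2)] Suppose there is a nonzero intertwining operator $L^t_{r,s}\times L^t(\lambda)\to L^t(\lambda')$. Then $\pm\lambda'=\lambda+kt+l$, with integers $|k|<r$, $|l|<s$ such that $k\equiv r-1$ and $l\equiv s-1$ modulo $2$.
\item[(V3)] The $C_1$-cofinite modules form a rigid semisimple vertex tensor category with simple objects $L^t_{r,s}=L^t_{r,1}\boxtimes L^t_{1,s}$. Its fusion rules are those of $SL_2\times SL_2$.
\end{itemize}

The highest weight vector $v$ of $L^t_{2,1}$ satisfies $L_{-1}^2v=tL_{-2}v$. Insert it at $z$, and insert primary vectors of momenta $\lambda,\mu,\lambda'$ at $0,1,\infty$. The resulting four-point functions satisfy the BPZ equation \cite{BPZ}. This is the Riemann equation with exponents
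\begin{equation}\label{bpz}
\tfrac12(1-t\pm\lambda)\ \text{at }0,\qquad \tfrac12(1-t\pm\mu)\ \text{at }1,\qquad \tfrac12(2t-1\pm\lambda')\ \text{at }\infty .
\end{equation}
Its coefficients are polynomial in $\lambda^2$ and $\lambda'^2$. We always take
\[
\mu=(r+1)t-s,\qquad r,s\ \text{odd and positive}.
\]
The solutions $g_\pm=(1-z)^{(1-t\pm\mu)/2}(1+O(1-z))$ form a basis, and are entire in $\lambda^2$ and $\lambda'^2$. Let $\mm$ be the monodromy around $0$. For $\lambda\notin\Z$ its eigenvectors are $f_\pm=z^{(1-t\pm\lambda)/2}(1+O(z))$, and their eigenvalues are distinct.

\begin{lemma}\label{hyp}
Let $\lambda'=\lambda$.
\begin{enumerate}
\item If $r=s=1$, the coefficient of $g_-$ in $\mm^{\pm1}g_-$ is $-\cos\pi\lambda/\cos\pi t$.
\item If $\lambda=at-b$ with $(a,b)\in\Q^2\setminus\Z^2$, or if $\lambda=0$, then neither $g_+$ nor $g_-$ is an eigenvector of $\mm$.
\item Let $\lambda=at-b$ with $a,b\in\Z$ and $a>0$. Then $g_-\notin\C f_-$ and $g_+\notin\C f_+$. Moreover,
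\[
g_-\in\C f_+\iff 2a=r+1,\ s<2b;\qquad g_+\in\C f_-\iff 2a=r+1,\ s>2b .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa_\pm=(1\pm\mu)/2$. These are irrational elements of $\Z+\Z t$, and
\[
g_\pm=z^{(1-t+\lambda)/2}(1-z)^{(1-t\pm\mu)/2}\,{}_2F_1(\kappa_\pm+\lambda,\kappa_\pm;2\kappa_\pm;1-z).
\]
For $\lambda\notin\Z$, Gauss's connection formula gives
\[
g_\pm=\frac{\Gamma(2\kappa_\pm)}{\Gamma(\kappa_\pm)}\left(\frac{\Gamma(-\lambda)}{\Gamma(\kappa_\pm-\lambda)}f_++\frac{\Gamma(\lambda)}{\Gamma(\kappa_\pm+\lambda)}f_-\right).
\]
Parts (2) and (3) follow by locating the poles of $\Gamma$. For $\lambda=0$ we use instead that ${}_2F_1(\kappa,\kappa;2\kappa;1-z)\sim-\Gamma(2\kappa)\Gamma(\kappa)^{-2}\log z$ as $z\to0$.

In (1) we have $\kappa:=\kappa_-=1-t$ and $\kappa_+=1-\kappa$. By the reflection formula, the coefficient is
\[
e^{\pm\pi i\kappa}\,\frac{e^{\pm\pi i\lambda}\sin\pi(\kappa-\lambda)-e^{\mp\pi i\lambda}\sin\pi(\kappa+\lambda)}{\sin\pi(\kappa-\lambda)-\sin\pi(\kappa+\lambda)}=\frac{\cos\pi\lambda}{\cos\pi\kappa}.
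\]
The case $\lambda\in\Z$ follows by continuity.
\end{proof}

Part (1) is the computation of a Verlinde loop operator, as in \cite{AGGTV}.

\section{Construction of the vertex algebra $\A(\n)$}

\subsection{Cycles and lattices}
The maps $x\mapsto n_j-1/x$ preserve $[1,\infty]$, so their composite has a fixed point there. This solves (\ref{tj}). For any solution with $t_j\ge1$, some $t_j$ is at least $2$, so
\[
\varepsilon:=t_1\cdots t_m>1 .
\]
The vector $(t_0,1)$ is an eigenvector of $\gamma$ with eigenvalue $\varepsilon$. Hence the solution is unique, $N=\varepsilon+\varepsilon^{-1}$, and the $t_j$ are irrational. From (\ref{tj}) we get
\begin{equation}\label{Blambda}
(Ba)_j=\lambda_j(a)-\frac{\lambda_{j-1}(a)}{t_{j-1}},\qquad (a,a)=\sum_{j=1}^m\frac{\lambda_j(a)^2}{t_j}.
\end{equation}
Up to sign, the determinant of $a\mapsto\lambda(a)$ on $Q_\pm\otimes\C$ is $\varepsilon\mp1$. So $Q_\pm$ is positive definite, of determinant $(\varepsilon\mp1)^2/\varepsilon=N\mp2$.

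The weight of $v_\rr$ is $\frac14\big((\rr,\rr)-(\rho,\rho)\big)$. For odd $\rr=\rho+2p$ this equals $(p,p)+(p,\rho)$, which is an \emph{even} integer. It is positive unless $\rr=\rho$, because
\[
(\rr,\rr)=\sum_j(n_j-2)r_j^2+\sum_j(r_j-r_{j+1})^2 .
\]

To handle $m=1$ we also admit the \emph{auxiliary cycles} $(n_1,n_2)=(n+2,1)$, $n\ge3$. For these we set $t_1=t+1$ and $t_2=t/(t+1)$, where $t>1$ and $t+1/t=n$. Then (\ref{tj}) holds and $\varepsilon=t$. Everything from (\ref{Blambda}) on remains true, except that the weights are now only nonnegative. Indeed $(\rr,\rr)=(n-2)r_1^2+(r_2-2r_1)^2$.

\subsection{Gluing}
Let $\mathcal C$ be the category of $C_1$-cofinite $U$-modules. By \cite{Mc2} it is the Deligne product of the categories in (V3). By \cite{HKL,CMY}, vertex algebra extensions of $U$ in $\operatorname{Ind}\mathcal C$ are the commutative algebras with trivial twist. Their modules in $\operatorname{Ind}\mathcal C$ are the local modules, and the two notions of tensor product agree.

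\begin{theorem}\label{constr}
Let $\n$ be a cycle, possibly auxiliary.
\begin{enumerate}
\item $\A=\A(\n)=\bigoplus_{\rr\ \mathrm{odd}}L_\rr$ has a structure of simple vertex operator algebra extending $U$, unique up to isomorphism. It is self-contragredient. The components $L_\rr\times L_\rr\to U$ and $L_{\rho+2e_i}\times L_\rr\to L_{\rr+2e_i}$ of its product are nonzero.
\item Let $m\ge2$. There are $\A$-modules $J_p=\bigoplus_{\rr\equiv\rho+p}L_\rr$, $p\in H$, with $J_p\otimes_\A J_{p'}\cong J_{p+p'}$. Put $J_i=J_{e_i}$. For odd $\rr$, the components
\[
L_{\rho+e_i}\times L_{\rr+e_i}\to L_\rr,\qquad L_{\rho+e_i}\times L_{\rr+e_i}\to L_{\rr+2e_i}
\]
of the intertwining operator $J_i\times J_i\to\A$ are nonzero.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Existence.} Let $\mathcal E_i$ and $\check{\mathcal E}_i$ be the subcategories of $\mathcal C$ generated by $L^{t_i}_{2,1}$ and by $L^{t_{i-1}}_{1,2}=L^{1/t_{i-1}}_{2,1}$. A rigid semisimple category with the fusion rules of $SL_2$ is a Temperley--Lieb category \cite{KW}. A braiding on it has the form $\alpha+\alpha^{-1}E$ on the square of the generator, where $E$ is the cup-cap and the loop value is $-\alpha^2-\alpha^{-2}$. So the braided category is determined by $\alpha$, and reversing the braiding inverts $\alpha$.

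The balancing axiom gives $\alpha^2=\e(t_i/2)$ for $\mathcal E_i$ and $\check\alpha^2=\e(1/2t_{i-1})$ for $\check{\mathcal E}_i$. By (\ref{tj}), $(\alpha\check\alpha)^4=1$. Hence there is a pointed braided category with simple objects $1,\delta$ in which $\delta$ has self-braiding $(\alpha\check\alpha)^{-1}$. The category generated by $L^{t_{i-1}}_{1,2}\boxtimes\delta$ is then braid-reversed equivalent to $\mathcal E_i$. The canonical algebra of this equivalence \cite{CKM} is a commutative algebra $K_i^0\oplus(K_i^1\boxtimes\delta)$, where
\[
K_i^p=\bigoplus_{r\equiv p+1\ (2)}L^{t_{i-1}}_{1,r}\boxtimes L^{t_i}_{r,1}.
\]
Each component of its product is the canonical element in the tensor product of a multiplicity space with its dual. So it is nonzero whenever the $SL_2$ fusion rules allow it. In particular $K^1_i\otimes_{K_i^0}K_i^1\to K_i^0$ is surjective, and hence an isomorphism, as for any Morita context.

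The monodromy of $L^t_{r,1}$ with $L^t_{1,s}$ is $(-1)^{(r-1)(s-1)}$. So the $K_i^0$ are commutative algebras in $\operatorname{Ind}\mathcal C$, also when $m=1$. For $m\ge2$ and $j\ne i$, the object $K^1_i$ centralizes $K^0_j$, and so does $K_i^0$. We put
\[
\A=K_1^0\boxtimes\cdots\boxtimes K_m^0,\qquad J_p=K_1^{p_1}\boxtimes\cdots\boxtimes K_m^{p_m}.
\]
The twist of $\A$ is trivial. The claims about products and tensor products follow from those for the factors. A nonzero ideal contains some $L_\rr$, and therefore contains $U$. So $\A$ is simple. The simple module $\A'$ contains a nonzero vector killed by $L_{-1}$, so $\A'\cong\A$ by \cite{Li}.

\emph{Uniqueness.} Let $V$ be a simple extension with the same decomposition. The $L_\rr$ with $\rr\in\rho+2\Z e_i$ span a subalgebra $K$. Simplicity of $V$ and the fusion rules give $L_\rr\cdot L_\rr\supset U$, so $K$ is simple. Induction to $K$-modules is fully faithful on the even parts of $\check{\mathcal E}_i$ and $\mathcal E_i$, and the two images coincide \cite{CKM}. This gives a braid-reversed equivalence $\psi$ between the even parts, and identifies induction with $X\boxtimes Y\mapsto\psi(X)\otimes Y$. The algebra $K$ is the image of the unit under the right adjoint of this functor. So it is the canonical algebra of $\psi$.

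The even part of a Temperley--Lieb category is generated by a pairing and a trivalent vertex on its generating object \cite{MPS}. An autoequivalence multiplies these by scalars $a$ and $b$. Evaluating the theta graph gives $b^2=a^3$, so rescaling the object by $b/a$ trivializes the autoequivalence. Thus $\psi$ is unique up to isomorphism, and $K\cong K_i^0$. Multiplication now gives a homomorphism $\A\to V$. It is injective because $\A$ is simple, and therefore bijective.
\end{proof}

\subsection{Cycles of length one}
The Urod algebra $\mathcal U_0$ is $L_1(\mathfrak{sl}_2)$ with a conformal vector of central charge $-5$ \cite{BFL}. Its two simple modules $\mathcal U_0,\mathcal U_1$ have characters
\begin{equation}\label{urodch}
\ch[\mathcal U_p]=\eta(\tau)^{-1}\sum_{l\equiv p+1\ (2)}q^{l^2/4}.
\end{equation}
For irrational $t$ there is a conformal embedding $Vir_{t+1}\otimes Vir_{t/(t+1)}\subset\mathcal U_0\otimes Vir_t$, under which
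\[
\mathcal U_p\otimes L^t_{r,r}\cong\bigoplus_{s\equiv p+1\ (2)}L^{t+1}_{r,s}\otimes L^{t/(t+1)}_{s,r}.
\]
See \cite{BFL,ACF} and \cite[Section 2]{CDN}. The uniqueness in Theorem \ref{constr} now gives:

\begin{cor}\label{urod}
For $n\ge3$ we have $\A(n+2,1)\cong\mathcal U_0\otimes\A(n)$.
\end{cor}

\emph{From here until Theorem \ref{semisimple}, we assume $m\ge2$ and allow $\n$ to be auxiliary.} When an index $i$ is fixed, we write $t=t_i$ and $\check t=1/t_{i-1}$. A check marks objects of the $(i-1)$-st Virasoro factor, read at the parameter $\check t$.

\section{$C_2$-cofiniteness of $\A(\n)$}\label{sec-c2}

Let $R=\A/C_2(\A)$, and let $\partial_j$ be the derivation of $R$ induced by $L^{(j)}_{-1}$.

\begin{lemma}\label{finite}
$R$ is a finitely generated $\C[\omega_1,\dots,\omega_m]$-module.
\end{lemma}

\begin{proof}
Let $R_\rr$ be the image of $L_\rr$ in $R$. It is the smallest subspace containing $v_\rr$ that is stable under the $\partial_j$ and multiplication by the $\omega_j$. It is finite over $\C[\omega_1,\dots,\omega_m]$, since $L_\rr$ is $C_1$-cofinite.

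Suppose $(B\rr)_i\ge3n_i$ for some $i$. Then $r_i\ge5$, and $k=3n_i-3-(B\rr)_i\le-2$. By Theorem \ref{constr}, the vector $(v_{\rho+2e_i})_{(k)}v_{\rr-2e_i}\in C_2(\A)$ is a nonzero multiple of $v_\rr$ modulo $L_{\rr-2e_i}+L_{\rr-4e_i}$. Hence $R_\rr\subset R_{\rr-2e_i}+R_{\rr-4e_i}$. The remaining $\rr$ satisfy $(\rr,\rr)<3\sum_i n_ir_i$, so there are finitely many of them.
\end{proof}

\begin{theorem}\label{c2}
$\A$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
Let $\xi:R\to\C$ be an algebra homomorphism, and put $\Lambda_j=\xi(\omega_j)$. By Lemma \ref{finite} it suffices to show that all $\Lambda_j$ vanish.

The homomorphism $\xi\circ e^{s\partial_j}:R\to\C[[s]]$ sends every $\omega_k$ to a constant. Its image is therefore integral over $\C$, and so equals $\C$. Thus $\xi\circ\partial_j=0$, and
\begin{equation}\label{ward}
\xi(L^{(j)}_{-n}x)=\delta_{n,2}\,\Lambda_j\,\xi(x)\qquad(n\ge1,\ x\in\A).
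\end{equation}

Fix $i$ and write $v_{\rho+2e_i}=\check v\otimes v\in L^{\check t}_{3,1}\otimes L^t_{3,1}$. The product of this module with itself is $\sum_{k=1,3,5}\check{\mathcal Y}_k\otimes\mathcal Y_k$, where the $k$-th term takes values in $L^{\check t}_{k,1}\otimes L^t_{k,1}$. Put
\[
F(\check z,z)=\sum_k\xi\big(\check{\mathcal Y}_k(\check v,\check z)\check v\otimes\mathcal Y_k(v,z)v\big).
\]
The weight of $v$ is $h=2t-1$, and
\[
\big(L_{-1}^3-2(h+1)L_{-2}L_{-1}+h(h+1)L_{-3}\big)v=0 .
\]
By (\ref{ward}), the modes $L_{-2}$ and $L_{-3}$ act on the insertion at $z$ as $\Lambda_i+hz^{-2}-z^{-1}\partial_z$ and $-2hz^{-3}+z^{-2}\partial_z$. With $\vartheta=z\partial_z$, this gives
\begin{equation}\label{ode}
(\vartheta+2h)(\vartheta+h)(\vartheta-h-1)F=4t\Lambda_i\,z^2\vartheta F .
\end{equation}
The same equation holds in $\check z$, with $\check t$ and $\Lambda_{i-1}$.

Let $w_1,w_3,w_5$ be the Frobenius solutions of (\ref{ode}) with exponents $-2h$, $-h$, $h+1$. These exponents are distinct modulo $\Z$. Therefore $F=\sum_kb_k\check w_k(\check z)w_k(z)$ with constants $b_k$, and $b_1\ne0$ because $\xi(\mathbf 1)=1$.

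Write $z^{2h}w_1=\sum_l\beta_lz^{2l}$. If $\Lambda_i\neq0$, then no $\beta_l$ vanishes, since $h$ is irrational, and $\beta_{l+1}/\beta_l\sim4t\Lambda_i/(2l)^2$. So in all cases $z^{2h}w_1$ is an entire function of exponential type exactly $2|t\Lambda_i|^{1/2}$.

On the diagonal we have
\[
\partial_{\check z}^a\partial_z^bF\,\big|_{\check z=z}=\xi\big(Y(\check L_{-1}^a\check v\otimes L_{-1}^bv,z)\,\check v\otimes v\big).
\]
This is a Laurent polynomial, since $\xi$ kills $C_2(\A)$. In terms of the Wronskian matrices $\check{\mathsf W},\mathsf W$ of the two bases, we get
\[
\check{\mathsf W}(z)\operatorname{diag}(b_1,b_3,b_5)=\mathsf P(z)\,(\mathsf W(z)^{T})^{-1},
\]
where $\mathsf P$ has Laurent polynomial entries. The matrix $(\mathsf W^T)^{-1}$ solves a first order linear system. By (\ref{ode}), the coefficient matrix of this system has a limit at $\infty$, with eigenvalues $0$ and $\pm2(t\Lambda_i)^{1/2}$. By Gronwall's inequality, $(\mathsf W^T)^{-1}$ has exponential type at most $2|t\Lambda_i|^{1/2}$ in $|\arg z|\le\pi$. The same bound therefore holds for $\check w_1$, so $|\check t\Lambda_{i-1}|\le|t\Lambda_i|$.

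Exchanging the two factors gives equality, that is, $|\Lambda_{i-1}|=t_{i-1}t_i|\Lambda_i|$. Going around the cycle we find $|\Lambda_i|=\varepsilon^2|\Lambda_i|$. Hence $\Lambda_i=0$.
\end{proof}

\section{Four-point functions in $\A(\n)$-modules}\label{sec-four}

\subsection{Charges}
By Theorem \ref{c2} and \cite{H2}, $\A$-modules have finite length and form a vertex tensor category. For the $\Z_{\ge0}$-graded case, needed for auxiliary cycles, see \cite{Mc1}. The image of an intertwining operator between two $C_1$-cofinite $U$-modules is $C_1$-cofinite \cite{Mi}. So $J_p\boxtimes J_{p'}$ lies in $\operatorname{Ind}\mathcal C$, and it is $J_{p+p'}$ by Theorem \ref{constr}. Thus each $J_i$ is a simple current of order two.

The double braiding of $J_i$ with $M$ is therefore $1\boxtimes\chi_i$, for a natural involution $\chi_i$ of $M$. Every module is a direct sum of \emph{homogeneous} modules, on which each $\chi_i$ is a sign. We write
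\[
\chi_i=(-1)^{n_i+\sigma_i},
\]
and call $\sigma\in(\Z/2)^m$ the \emph{charge} of $M$. The signs $\chi_i$ are multiplicative under $\boxtimes$.

\subsection{Minimal momenta}
By (V1), an $\A$-module $M$ is a direct sum of $U$-blocks, each of finite length. For $\lambda=(\lambda_1,\dots,\lambda_m)$, consider the block of $M$ corresponding to $\bigotimes_jL^{t_j}(\lambda_j)$. Let $\Omega_\lambda(M)$ be the joint generalized eigenspace of the $L_0^{(j)}$ in this block, with eigenvalues $h_{t_j}(\lambda_j)$. The functor $\Omega_\lambda$ is exact. Let $\pr$ be the projection of $M$ onto $\Omega=\Omega_\lambda(M)$.

We call $\lambda$ \emph{minimal} for $M$ if $\Omega$ is nonzero and has the lowest total weight in its block of $M$. Every nonzero block has a minimal momentum. If $\lambda$ is minimal, then $L^{(j)}_n\Omega=0$ and $\pr L^{(j)}_{-n}=0$ for $n>0$. We then define
\[
\Phi(x)=\pr Y_M(x,1)|_\Omega\quad(x\in\A),\qquad \Phi_\rr=\Phi(v_\rr),\qquad\text{so that }\Phi_\rho=\mathrm{id}.
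\]
Suppose the $L_0^{(j)}$ are scalars on $\Omega$. Then the Ward identities express $\Phi(x)$, for $x\in L_\rr$, as a multiple of $\Phi_\rr$, with a coefficient depending only on $x$ and $\lambda$.

\begin{lemma}\label{scalar}
Let $\lambda$ be minimal for $M$.
\begin{enumerate}
\item For $u\in\Omega$ we have $\Omega_\lambda(\A\cdot u)=\Phi(\A)u$. The space $\Phi(\A)$ is an algebra.
\item Suppose that $\Phi(\A)=\C$, and that $\Omega_\lambda$ is nonzero on every composition factor of $M$. Then $M$ is a direct sum of copies of one simple module, on which $\Omega_\lambda$ has dimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
The submodule $\A\cdot u$ is spanned by the vectors $x_{(n)}u$, which gives the first formula. Apply it to a basis of $\Omega$, viewed as one vector of $M^{\oplus\dim\Omega}$. This shows that $\Phi(\A)$ is closed under composition.

In (2), every nonzero $u\in\Omega$ generates a submodule with one-dimensional $\Omega_\lambda$, and this submodule must be simple. These submodules generate $M$. Two of them cannot be non-isomorphic, since then the sum of their generators would generate a non-simple module.
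\end{proof}

\subsection{The basic identity}
Let $M$ be homogeneous and let $\lambda$ be minimal for $M$. Fix $i$ and an odd $\rr$. Consider two copies of the equation (\ref{bpz}):
\begin{itemize}
\item in the variable $z$, with parameter $t$, momentum $\lambda_i$ at $0$ and $\infty$, and $(r,s)=(r_i,r_{i+1})$;
\item in the variable $\check z$, with parameter $\check t$, momentum $\check\lambda=-\lambda_{i-1}/t_{i-1}$ at $0$ and $\infty$, and $(r,s)=(r_i,r_{i-1})$.
\end{itemize}
We regard them as equations for functions with values in $\operatorname{End}\Omega$. To do so, we replace the conformal weights at $0$ and $\infty$ by right and left multiplication by $L_0^{(i)}$, respectively $L_0^{(i-1)}$. These four operators commute, so we may substitute them into $g_\pm$ and $\check g_\pm$.

\begin{proposition}\label{four}
There are nonzero constants $C_\pm$ such that the function
\begin{equation}\label{F}
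F=C_-\,\check g_-(\check z)\,g_-(z)\,\Phi_\rr+C_+\,\check g_+(\check z)\,g_+(z)\,\Phi_{\rr+2e_i}
\end{equation}
has the following properties.
\begin{enumerate}
\item $(\check\mm\otimes\mm)F=\chi_iF$.
\item The expansion of $F$ at the origin is a sum of contributions of blocks of $J_i\boxtimes M$. Each such block is obtained from that of $\lambda$ by replacing $(\check\lambda,\lambda_i)$ with $(\check\lambda+\check\zeta\check t,\lambda_i+\zeta t)$, for some signs $\check\zeta,\zeta$. Modulo $\Z$, it contributes the exponents $(1-\check t+\check\zeta\check\lambda)/2$ in $\check z$ and $(1-t+\zeta\lambda_i)/2$ in $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x=v_{\rho+e_i}\in L^{\check t}_{2,1}\otimes L^t_{2,1}$ and $y=v_{\rr+e_i}$. Let $\mathcal Y_1$ be the canonical intertwining operator $J_i\times M\to J_i\boxtimes M$. Associativity and skew-symmetry give an intertwining operator $\mathcal Y_2:J_i\times(J_i\boxtimes M)\to M$ such that
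\begin{equation}\label{assoc}
\mathcal Y_2(y,1)\,\mathcal Y_1(x',z)=Y_M\big(\mathcal Y(x',z-1)y,1\big)\qquad(x'\in J_i,\ \tfrac12<z<1).
\end{equation}
Here $\mathcal Y$ is a nonzero multiple of the operator in Theorem \ref{constr}(2).

We separate the variables on both sides. On the left, put $T=\check z^{L_0^{(i-1)}}z^{L_0^{(i)}}$ and
\[
F_1(\check z,z)=\pr\,\mathcal Y_2(y,1)\,T\,\mathcal Y_1(T^{-1}x,1)\,T^{-1}\big|_\Omega .
\]
The operator $T\mathcal Y_1(T^{-1}x,1)T^{-1}$ is a primary field at $\check z$ for the $(i-1)$-st factor and at $z$ for the $i$-th factor. It commutes with the other factors. So $F_1$ satisfies both BPZ equations. By (V2), it has the form described in (2). It converges, because the singular points are regular.

On the right, each of the two components of $\mathcal Y$ is a tensor product of Virasoro intertwining operators. Evaluate the factors $i-1$ and $i$ at $\check z-1$ and $z-1$, respectively, and apply $\Phi$. Each resulting series satisfies both BPZ equations, so it is determined by its leading term. The leading coefficients are nonzero multiples of $\Phi_\rr$ and $\Phi_{\rr+2e_i}$. This gives the function $F$ in (\ref{F}).

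Now take $x'=(L_{-1}^{(i-1)})^a(L^{(i)}_{-1})^bx$ in (\ref{assoc}). We see that $F_1$ and $F$ agree on the diagonal $\check z=z$ together with all partial derivatives. Hence $F_1=F$. These derivatives are multiplied by $\chi_i$ when $z$ circles the origin, because $\mathcal Y_1(x',e^{2\pi i}z)=\chi_i\mathcal Y_1(x',z)$. This proves (1).
\end{proof}

\begin{proposition}\label{label}
Let $M$ be homogeneous of charge $\sigma$, and let $\lambda$ be minimal for $M$.
\begin{enumerate}
\item There is a \emph{label} $a\in P_+$ or $a\in P_-$ with $\lambda_j=\pm\lambda_j(a)$ for all $j$ and $Ba\equiv\sigma\pmod2$.
\item If $a$ is not integral, then no pair $(a_j,a_{j+1})$ lies in $\Z^2$, and $a$ is unique up to sign.
\item Suppose that $a$ is not integral, or that $a=0$, or that all $a_j\neq0$. Then every $L_0^{(j)}$ is a scalar on $\Omega_\lambda(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
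Define operators $\ell_j^2$ on $\Omega$ by $L_0^{(j)}=h_{t_j}(\ell_j)$. Take $\rr=\rho$ in Proposition \ref{four}, and compare the coefficients of $\check g_-g_-$ in $(1\otimes\mm)F=\chi_i(\check\mm^{-1}\otimes1)F$. Left and right multiplication agree on $\Phi_\rho=\mathrm{id}$, so Lemma \ref{hyp}(1) applies. Since $\cos\pi\check t=(-1)^{n_i}\cos\pi t$, we get
\begin{equation}\label{cos}
\cos\pi\ell_i=(-1)^{\sigma_i}\cos(\pi\ell_{i-1}/t_{i-1})\qquad\text{on }\Omega .
\end{equation}

Fix the sign of $\lambda_0$. By (\ref{cos}), we can choose the signs of $\lambda_1,\dots,\lambda_m$ successively so that $\lambda_j-\lambda_{j-1}/t_{j-1}\in\sigma_j+2\Z$. Then $\lambda_m=\pm\lambda_0$, so $\lambda=\lambda(a)$ for some $a\in Q_\pm\otimes\C$. Now (\ref{Blambda}) gives (1).

If two consecutive entries of $a$ are integers, then all entries are, since $Ba$ is integral. So for non-integral $a$ no $\lambda_j$ is an integer, and each of the sign choices above is forced. This proves (2).

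In the first and third cases of (3), no $\lambda_j$ is an integer. Write $\ell_j=\lambda_j+\delta_j$ with $\delta_j$ nilpotent. The function $\cos\pi x$ is locally invertible at $\lambda_j$, so (\ref{cos}) gives $\delta_j=\delta_{j-1}/t_{j-1}$. Hence $\pm\delta_0=\delta_m=\delta_0/\varepsilon$, and all $\delta_j$ vanish. If $a=0$, we use that $\cos\pi\sqrt x$ is locally invertible at $0$. Then $\ell_j^2=\ell_{j-1}^2/t_{j-1}^2$, and again all $\ell_j^2$ vanish.
\end{proof}

The \emph{class} of a label $a$ is its image in $H$ if $a$ is integral, and its image in $(D_\pm\setminus H)/\{\pm1\}$ otherwise. The class determines $\sigma$. Conversely, given $\sigma$, the congruence $Ba\equiv\sigma$ recovers the class from $\pm(a_0,a_1)$ modulo $2$. By (V1) this invariant is constant on a block, and by (V2) it is preserved by the action of $\A$. We conclude:

\begin{cor}\label{classes}
Every $\A$-module is a direct sum of homogeneous submodules, each having all its labels in a single class.
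\end{cor}

For integral $a$, the block of $\lambda(a)$ depends only on $\kk=(|a_j|)_j$. We call it \emph{block $\kk$}.

\section{Rationality of $\A(\n)$}

\subsection{Non-integral classes}

\begin{lemma}\label{rigid}
Let $M$ be homogeneous with $\Omega_{\lambda(a)}(M)\ne0$, where $a\in P_\pm$ is non-integral or zero. Then $\Phi(\A)=\C$ on this space.
\end{lemma}

\begin{proof}
The block of $\lambda(a)$ has only one simple module, so $\lambda(a)$ is minimal. By Proposition \ref{label}(3), it suffices to show that all $\Phi_\rr$ are scalars. This is true for $\rr=\rho$. Suppose that $\Phi_\rr$ is a scalar and $\Phi_{\rr+2e_i}$ is not. Reduce (\ref{F}) modulo scalar operators. Then $\check g_+g_+$ is an eigenvector of $\check\mm\otimes\mm$, so $g_+$ is an eigenvector of $\mm$. This contradicts Lemma \ref{hyp}(2).
\end{proof}

\begin{proposition}\label{nonint}
Let $x\in D_\pm\setminus H$. Every module of class $\pm x$ is semisimple. There is at most one simple module $M_x$ of this class, and if it exists then $\ch[M_x]=\Theta^\pm_x$.
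\end{proposition}

\begin{proof}
Let $a$ be a non-integral label of a homogeneous module $M$. Take $\lambda=\lambda(a)$ and $\rr=\rho$, and expand $F$ in the basis $\check f_{\check\zeta}f_\zeta$. Since $\lambda_i+\check\lambda=(Ba)_i$, the products $\check f_\pm f_\pm$ have monodromy $\chi_i$. The products $\check f_\pm f_\mp$ have monodromy $\chi_i\e(\mp\lambda_i)\ne\chi_i$, so they do not occur in $F$.

The $\check g_-$-component of $F$ is $C_-g_-$. It involves both $f_+$ and $f_-$, by Lemma \ref{hyp}(2). So both $\check f_+f_+$ and $\check f_-f_-$ occur. By Proposition \ref{four}(2), the module $J_i\boxtimes M$ contains the momenta $\lambda(a\pm e_i)$.

The module $J_i$ has class $\rho+e_i$, so $\chi_j=(-1)^{(Be_i)_j}$ on $J_i$. Hence $J_i\boxtimes M$ has charge $\sigma+Be_i$, and $a\pm e_i$ are labels for it. Repeat the argument, using $J_i\boxtimes J_i\cong\A$. We find that $a\pm2e_i$ are labels of $M$.

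Thus every nonzero module of class $\pm x$ has $\Omega_{\lambda(a)}\neq0$ for all $a\in x$. These momenta are distinct, by Proposition \ref{label}(2) and because $x\ne-x$. Their Verma modules are simple. Now apply Lemma \ref{rigid} and Lemma \ref{scalar}(2).
\end{proof}

\subsection{Integral classes}
By Lemmas \ref{rigid} and \ref{scalar}(2), there is at most one simple module $X_0$ with $\Omega_0(X_0)\ne0$, and it has no self-extensions. For $y\in H$ put $A_y=J_{y-\rho}$ and, if $X_0$ exists, $X_y=J_y\boxtimes X_0$. These modules are simple, and have class $y$ by (V2).

\begin{proposition}\label{integral}
Every simple module of integral class is isomorphic to some $A_y$ or $X_y$.
\end{proposition}

\begin{proof}
Let $M$ be such a module. Among the nonzero blocks $\kk$ of all the modules $J_p\boxtimes M$, choose one with $\sum_j k_j$ least. Replacing $M$, we may assume that it is a block of $M$. If $\kk=0$, then $M\cong X_0$.

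Suppose $k_i>0$. Let $\lambda$ be a minimal momentum in block $\kk$, and write $\lambda_i=k_it-b$, where $|b|=k_{i+1}$. Block $\kk-e_i$ of $J_i\boxtimes M$ is zero, so only $\zeta=+$ occurs in Proposition \ref{four}(2). Hence, for every odd $\rr$, both $g_-\Phi_\rr$ and $g_+\Phi_{\rr+2e_i}$ lie in the generalized eigenspace of $\mm$ for the eigenvalue of $f_+$.

Take $\rr=\rho$, and apply $g_-\Phi_\rho$ to an eigenvector of $L_0^{(i)}$. We see that the scalar function $g_-$ lies in $\C f_+$. By Lemma \ref{hyp}(3), $k_i=1$ and $b\ge1$. In particular $k_{i+1}>0$, so we can continue around the cycle. We obtain $\lambda=\lambda(\rho)$.

The $L_0^{(j)}$ are now scalars on $\Omega$, by Proposition \ref{label}(3). Since $g_+\notin\C f_+$, we get $\Phi_{\rr+2e_i}=0$ for all odd $\rr$ and all $i$. The same holds for the module $\A$. Lemma \ref{scalar}(2), applied to $M\oplus\A$, gives $M\cong\A$.
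\end{proof}

\begin{lemma}\label{dominant}
Let $M$ be homogeneous. If its block $\rho$ is nonzero, then $\Omega_{\lambda(\rho)}(M)\ne0$.
\end{lemma}

\begin{proof}
A minimal momentum in this block has $\lambda_j=t_j-b_j$ with $b_j=\pm1$, and the $L^{(j)}_0$ are scalars on $\Omega$. Suppose some $b_j$ equals $-1$. After rotating the indices, we may assume $b_0=b_m=-1$.

Put $\rr^i=\rho+2(e_1+\dots+e_i)$. For $1\le i\le m$, apply Proposition \ref{four} at the index $i$ with $\rr=\rr^{i-1}$. The checked equation has momentum $\pm(\check t-b_{i-1})$ and $r=1$. It has $s=1$ if $i=1$, and $s=3$ otherwise. In both cases $s>2b_{i-1}$. So by Lemma \ref{hyp}(3), $\check g_+$ is an eigenvector of $\check\mm$ and $\check g_-$ is not.

If $\Phi_{\rr^{i-1}}\neq0$ and $\Phi_{\rr^i}=0$, then (\ref{F}) makes $\check g_-$ an eigenvector. So by induction all $\Phi_{\rr^i}$ are nonzero. Now take $i=m$, and reduce (\ref{F}) modulo the $\check\mm$-stable line $\C\check g_+$. We find that $g_-$ is an eigenvector of $\mm$. Since $b_m=-1$, this contradicts Lemma \ref{hyp}(3).
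\end{proof}

\begin{proposition}\label{vac}
For every simple module $X$ we have $\operatorname{Ext}^1(\A,X)=\operatorname{Ext}^1(X,\A)=0$.
\end{proposition}

\begin{proof}
By duality it suffices to split an extension $0\to X\to W\to\A\to0$. By Corollary \ref{classes} we may assume that $W$ has class $\rho$. Write $\Omega$ for the functor $\Omega_{\lambda(\rho)}$.

Suppose that $X\cong\A$, or that block $\rho$ of $X$ is zero. Then block $\rho$ of $W$ has no vectors of weight one. So a lift of $\mathbf 1$ to $\Omega(W)$ is killed by $L_{-1}$, and it defines a splitting \cite{Li}.

Otherwise $X\not\cong\A$, and $\Omega(X)\ne0$ by Lemma \ref{dominant}. We use Gelfand's trick. By Proposition \ref{label}(3), the algebra $\Phi(\A)$ of the module $W\oplus W'$ is spanned by the $\Phi_\rr$. Each $v_\rr$ is primary of even weight. So $\Phi_\rr$ acts on $\Omega(W')=\Omega(W)^*$ by the transpose of its action on $\Omega(W)$. Thus every element of the algebra has the form $(\phi,\phi^T)$. Since products also have this form, the algebra is commutative.

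By Lemma \ref{scalar}(1), $\Omega(X)$ is a simple module over this algebra, so it has dimension one. Its character differs from that of $\Omega(\A)$, by Lemma \ref{scalar}(2) applied to $X\oplus\A$. Hence the two-dimensional space $\Omega(W)$ contains an eigenvector $u\notin X$. Then $\Omega(\A\cdot u)=\C u$, so $\A\cdot u$ is a complement to $X$.
\end{proof}

\begin{theorem}\label{semisimple}
For every cycle $\n$ of length $m\ge1$, possibly auxiliary, $\A(\n)$ is $C_2$-cofinite and rational.
\end{theorem}

\begin{proof}
Let $m\ge2$. There are no extensions between modules of different classes. There are none within a non-integral class, by Proposition \ref{nonint}. In the class $y\in H$, the only possible simple modules are $A_y$ and $X_y$. Tensoring with a simple current reduces extensions involving $A_y$ to Proposition \ref{vac}, and self-extensions of $X_y$ to those of $X_0$. So every grading-restricted generalized module is semisimple. Over a $C_2$-cofinite algebra, every $\Z_{\ge0}$-gradable weak module is a sum of such modules. Hence $\A$ is rational.

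For $m=1$ we use Corollary \ref{urod}. The $C_2$-algebra of a tensor product is the tensor product of the $C_2$-algebras. Every submodule of $\mathcal U_0\otimes M$ has the form $\mathcal U_0\otimes M_1$. So both properties pass from $\A(n+2,1)$ to $\A(n)$.
\end{proof}

If $\n$ is not auxiliary, then $\A(\n)$ is of CFT type. It is therefore strongly rational, and its module category is modular \cite{H1}.

\section{Modularity of the characters of $\A(\n)$}

We now prove Theorem \ref{main2}. In particular, we show that the modules $M_x$ and $X_y$ exist.

\begin{lemma}\label{multi}
For every simple module $M$,
\[
\ch[M](-1/\tau_1,\dots,-1/\tau_m)=\sum_{\tilde M}S_{M,\tilde M}\ch[\tilde M](\tau_1,\dots,\tau_m).
\]
Under the same substitution, $\Theta^\pm_x$ becomes $d_\pm\sum_{x'\in D_\pm}\langle x,x'\rangle\Theta^\pm_{x'}$.
\end{lemma}

\begin{proof}
The spectrum of each $L_0^{(j)}$ is real and bounded below, so $\ch[M]$ converges for all $\tau_j$ in the upper half-plane. Consider the trace function of $\prod_jL^{(j)}[-2]^{k_j}\mathbf 1$. By Zhu's recursion \cite{Zhu}, it is obtained from $\ch[M]$ by applying a monic modular differential operator of order $k_j$ in each $\tau_j$, and then restricting to the diagonal. These operators do not depend on $M$. So by Zhu's theorem, the difference of the two sides vanishes on the diagonal together with all its derivatives. The second claim is Poisson summation, by (\ref{Blambda}).
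\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
First let $m\ge2$, with $\n$ possibly auxiliary. By (V1), $\ch[L_\rr]$ is the alternating sum of the Verma characters with momenta $(t_jr_j\mp r_{j+1})_j$. The terms with positive sign correspond to the pairs $\pm a\in Q_+$ with $|a_j|=r_j$. The terms with negative sign correspond to such pairs in $Q_-$. Sequences with a zero entry contribute equally to $\Theta_y^+$ and $\Theta^-_y$, as one sees by changing all signs after the first zero. Hence
\[
\ch[A_y]=\tfrac12(\Theta^+_y-\Theta^-_y).
\]

If all $a_j\ne0$, the momentum $\lambda(a)$ determines $\pm a$. So the functions $\Theta^\pm_x$, for $x\in D_\pm/\{\pm1\}$, are linearly independent. By Lemma \ref{multi}, the function
\[
d_+\sum_{x\in D_+}\langle\rho,x\rangle\Theta^+_x-d_-\sum_{x\in D_-}\langle\rho,x\rangle\Theta^-_x
\]
is a linear combination of characters of simple modules, and here $\langle\rho,x\rangle=\pm1$. We compare momenta, using Propositions \ref{nonint} and \ref{integral}. First, every $M_x$ exists. Second, $d_+\Theta_y^+-d_-\Theta_y^-$ is a combination of characters of class $y$. Since $d_+\ne d_-$, the module $X_y$ exists and
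\[
\ch[X_y]=\alpha\Theta_y^++\beta\Theta_y^-,\qquad\alpha+\beta\ne0 .
\]
Moreover $\alpha\ge0$, because $2\alpha=\dim\Omega_{\lambda(\rr)}(X_y)$ for any positive $\rr\equiv y$.

The matrix $S$ is symmetric \cite{H1}. For auxiliary cycles, this follows from Corollary \ref{urod} and (\ref{urodch}). Choose $x\in D_-\setminus H$ and put $\theta=d_-\langle x,y\rangle\ne0$. We have $\Theta_y^-=(\ch[X_y]-2\alpha\ch[A_y])/(\alpha+\beta)$, so Lemma \ref{multi} gives
\[
S_{A_y,M_x}=-\theta,\quad S_{M_x,A_y}=-\frac{2\alpha\theta}{\alpha+\beta},\quad S_{X_y,M_x}=2\beta\theta,\quad S_{M_x,X_y}=\frac{\theta}{\alpha+\beta}.
\]
Symmetry forces $\alpha=\beta=\frac12$.

Now let $\n=(n)$, and apply the above to $\A(n+2,1)=\mathcal U_0\otimes\A(n)$. Here $(e_2,e_2)=1$. So the lattice $Q_\pm$ of $(n+2,1)$ is the orthogonal sum of $\Z e_2$ and the lattice $Q_\pm$ of $(n)$, compatibly with $H$ and the class of $\rho$. Comparing characters gives $J_2\cong\mathcal U_1\otimes\A(n)$. The simple modules of the form $\mathcal U_0\otimes M$ are therefore those with $\chi_2=1$, that is, those whose labels have $(a,e_2)$ odd. Put $\tau_1=\tau_2$ in their characters and divide by $\ch[\mathcal U_0]$. This gives the stated list of modules and characters for $\A(n)$. The $A_y$ are simple currents because the $\mathcal U_0\otimes A_y$ are.

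For every $m$ the characters are linearly independent, so Lemma \ref{multi} determines $S$ and gives the stated entries.
\end{proof}

The number of simple modules is $2\cdot2^m+2^{m-1}(N-3)+2^{m-1}(N+1)=2^m(N+1)$. This completes the proof of Theorem \ref{main1}.

\section{The cases $m=1$ and $N$ odd}

\begin{cor}\label{flohr}
The algebra $\mathcal W(2,8k)$ is strongly rational for every $k\in\frac14\Z_{>0}$, and has $8k+6$ simple modules. For $k\in\Z_{>0}$, $\mathcal W(2,3k)$ is a strongly rational vertex operator algebra. For $k\in\frac12+\Z_{\ge0}$ it is a vertex operator superalgebra, and a simple current extension of its strongly rational even part.
\end{cor}

\begin{proof}
The first claim is Theorem \ref{main1} for $\n=(4k+2)$. By its character, the simple current $A_0$ is $\bigoplus_{r\ \mathrm{even}}L^t_{r,r}$. It has order two and twist $\e(3k)$. By Theorem \ref{main2}, its dimension is $(-1)^{4k}$. So for $2k\in\Z$, the sum $\A\oplus A_0$ is a vertex algebra or superalgebra according as $\e(3k)=1$ or $-1$ \cite{CKL}. Simple current extensions preserve rationality and $C_2$-cofiniteness \cite{Ya}.
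\end{proof}

\begin{remark}
For $\n=(3)$ we get $c=-5$, eight simple modules, and $S_{\A,\A}=-(1+1/\sqrt5)/\sqrt8$. These are the values for the product of the Virasoro minimal models $(2,5)$ and $(3,5)$.
\end{remark}

Put $G_\pm=P_\pm/Q_\pm$. This is a group of order $N\mp2$.

\begin{cor}\label{odd}
Let $N$ be odd. The module category of $\A(\n)$ is the product of a pointed modular category of rank $2^m$ and a modular category $\mathcal D(\n)$ of rank $N+1$. The simple objects of $\mathcal D(\n)$ are $A_\rho$, $X_\rho$ and $M_{\rho+2g}$, where $0\ne g\in G_\pm$ is taken up to sign. Their twists are $1$, $1$ and $\e((g,g))$. Up to a scalar, the $S$-matrix of $\mathcal D(\n)$ is given by the formulas of Theorem \ref{main2}, with $H$, $D_\pm$ and $\langle x,x'\rangle$ replaced by $0$, $G_\pm$ and $\cos4\pi(g,g')$.
\end{cor}

\begin{proof}
Since $N$ is odd, $D_\pm$ is the orthogonal sum of $H$ and $2P_\pm/2Q_\pm\cong G_\pm$. So the $A_y$ form a modular subcategory, which splits off by \cite{Mu}. By Theorem \ref{main2}, a simple module centralizes this subcategory exactly when the $H$-component of its class is $\rho$. The twists are read off from the characters.
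\end{proof}

For odd $\nu$, the Haagerup--Izumi data $\mathcal D^0\mathrm{Hg}_\nu$ of \cite{EG} have the same shape with $N=\nu^2+2$, but with the opposite sign of $\sqrt{N+2}$. The first group is $(\Z/\nu)^2$ with the hyperbolic form. The second is $\Z/(N+2)$ with the form $\frac{N+1}2\cdot\frac{l^2}{N+2}$.

\begin{cor}\label{HI}
Let $\nu$ and $m$ be odd, and let $\n=(\nu+2,2,\dots,2)$ have length $m$. Then $N=\nu m+2$ and
\[
G_+\cong\Z/\nu\times\Z/m\ \text{ with form }\frac{k^2}{\nu}-\frac{l^2}{m},\qquad G_-\cong\Z/(N+2)\ \text{ with form }\frac{ml^2}{N+2}.
\]
For $m=\nu$, the modular data of $\mathcal D(\n)$ are Galois conjugate to $\mathcal D^0\mathrm{Hg}_\nu$. In particular, $\mathcal D(5,2,2)$ realizes a Galois conjugate of the data of the Haagerup center.
\end{cor}

\begin{proof}
We have $(a,a)=\nu a_1^2+\sum_j(a_j-a_{j+1})^2$. So $Q_+$ is the orthogonal sum of $\sqrt\nu\,\Z$ and the root lattice of type $A_{m-1}$. This gives $N$ and $G_+$. By Cramer's rule, the dual basis vector $e_1^*\in P_-$ has norm $m/(N+2)$. Since $m$ and $N+2$ are coprime, it generates $G_-$.

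For $m=\nu$, the form on $G_+$ is hyperbolic. Choose $\ell$ with $\ell\equiv1\pmod\nu$ and $2\nu\ell\equiv-1\pmod{N+2}$. The Galois automorphism raising roots of unity to the power $\ell$ turns the twists into those of $\mathcal D^0\mathrm{Hg}_\nu$. It multiplies $\sqrt{N+2}$ by the Jacobi symbol $\big(\frac{-2\nu}{\nu^2+4}\big)$. This symbol is $-1$, by quadratic reciprocity and because $\nu^2+4\equiv5\pmod8$.
\end{proof}

\section{Future work}

We leave two questions open.
\begin{enumerate}
\item The construction should extend to principal $W$-algebras of simply-laced type, with one lattice for each conjugacy class of the Weyl group in place of $Q_\pm$. We expect these algebras to be strongly rational. Our proof uses the hypergeometric equation and does not cover them.
\item We determined the modular data of $\mathcal D(\n)$, but did not identify the category with one constructed by other means. It would be interesting to compare it with the Drinfeld centers of the categories in \cite{HuT,GSY,RW}.
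\end{enumerate}

\end{document}
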